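# Ramsey numbers of degenerate graphs and the chromatic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Lin recently showed that a $d$-degenerate graph $H$ with $n$ vertices and chromatic number $q$ has Ramsey number at most $2^{O(dq)}n$. Sudakov conjectured that no dependence on $q$ is needed. We reduce this dependence exponentially, at the price of a factor $n^{o(1)}$, by proving
$$r(H)\le n\exp\big((\log q)^{1+o(1)}(d+\sqrt{d\log n})\big).$$
The main step is an Erdős–Szemerédi type theorem for degenerate graphs.

## 1 Introduction

The *Ramsey number* $r(H)$ is the least $N$ for which every red-blue coloring of the edges of $K_N$ has a monochromatic copy of $H$. A basic aim of graph Ramsey theory is to find simple parameters of $H$ that determine the rough size of this number.

A graph is *$d$-degenerate* if its vertices can be ordered so that each has at most $d$ earlier neighbors. If $H$ has $n$ vertices and degeneracy exactly $d$, then a random coloring and the trivial bound $r(H)\ge n$ give $\log r(H)=\Omega(d+\log n)$. It is conjectured that this is always tight (see [6] and [3, Conjecture 2.16]). Sudakov [14], after proving Erdős' conjecture that graphs with $m$ edges and no isolated vertices have Ramsey number $2^{O(\sqrt m)}$, proposed the stronger estimate $r(H)\le 2^{O(d)}n$.

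The study of these graphs goes back to Burr and Erdős [1], who asked whether $r(H)=O_d(n)$. Kostochka and Sudakov [10] proved a nearly linear bound, which Fox and Sudakov [7] improved to $2^{O_d(\sqrt{\log n})}n$. Lee [11] answered the question, with a constant doubly exponential in $d$. Very recently Draganić and Sudakov [4] obtained the optimal bound $2^{O(\Delta)}n$ for graphs of maximum degree $\Delta$, and Chen and Lin [2] proved
$$r(H)\le 2^{O(dq)}n\le 2^{O(d^2)}n \tag{1}$$
for $d$-degenerate graphs of chromatic number $q$. In another direction, the greedy method of Graham, Rödl and Ruciński [8], as adapted in [7], determines $\log r(H)$ up to a factor $O(\log^2 d)$.

Here we replace the factor $q$ in (1) by essentially $\log q$, while keeping the bound nearly linear in $n$.

**Theorem 1.1.** *There is an absolute constant $c$ such that, for $q\ge16$, every $d$-degenerate $q$-colorable graph $H$ on $n$ vertices satisfies*
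$$r(H)\le n\exp\Big(c\,\log q\,(\log\log q)^2\big(d+\sqrt{d\log n}\big)\Big).$$

Thus $d+\log n$ determines $\log r(H)$ up to a factor $(\log q)^{1+o(1)}$, where one may always take $q\le d+1$ for large $d$. Also, for fixed $\epsilon>0$, we get $r(H)=n^{1+o(1)}$ whenever $d\le \log n/(\log\log n)^{2+\epsilon}$. This range is nearly optimal, since a clique of order $3\log_2 n$ already has Ramsey number above $n^{3/2}$. From (1) one gets the same conclusion for $d=o(\sqrt{\log n})$. The theorem does not settle either of the two conjectures above, and (1) remains stronger when $n$ is very large.

Erdős and Szemerédi [5] showed that colorings with one sparse color have unusually large monochromatic cliques. Our main tool is a result of this kind for degenerate graphs. The *density* of a color between two sets $X,Y$, which may intersect, is the proportion of pairs $(x,y)\in X\times Y$ that form an edge of that color. Its density *in* $X$ is the case $Y=X$.

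**Theorem 1.2.** *There is an absolute constant $c$ with the following property. Let $H$ be $d$-degenerate with $n$ vertices, let $K\ge1$ and $e^{-K}\le\epsilon\le1$, and put $L=\log(2n)$ and*
$$\Lambda=c\big(\epsilon K^3d+K^2\sqrt{\epsilon dL}+L/d+K\log(2d)\big).$$
*If $N\ge ne^{\Lambda}$ and a coloring of $K_N$ has red density at most $\epsilon$ and no blue copy of $H$, then there are sets $X,Y$ of size at least $e^{-\Lambda}N$ between which blue has density at most $8e^{-K}$.*

The usual greedy argument loses a factor $e^{Kd}$ here, however small $\epsilon$ is.

Section 2 develops the tools, Section 3 proves both theorems, and Section 4 discusses what remains open. Logarithms are natural unless a base is shown. Throughout, $H$ is $d$-degenerate with $n$ vertices, $d\ge1$, and $L=\log(2n)$. Constants are not optimized.

## 2 A potential for candidate sets and other tools

We first cut $H$ into groups of moderate maximum degree.

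**Lemma 2.1.** *For every integer $Q\ge1$, the vertices of $H$ can be ordered and split into $Q$ consecutive groups so that each vertex has at most $3d$ earlier neighbors and at most $3de^{L/Q}$ neighbors in its own group.*

**Proof.** Take an ordering in which each vertex has at most $d$ earlier neighbors. Going backwards, define $\lambda_v=1+\frac1{2d}\sum_w\lambda_w$, where $w$ runs over the later neighbors of $v$. Then $\sum\lambda_v\le n+\frac12\sum\lambda_v$, so all weights lie in $[1,2n]$. For $\rho\ge1$, the vertex $v$ has at most $d+2d\rho\le3d\rho$ neighbors of weight at least $\lambda_v/\rho$. Now reorder by decreasing weight, and form the groups by cutting $[1,2n]$ into $Q$ intervals whose endpoints have ratio $e^{L/Q}$. $\Box$

The next lemma is the standard passage from sparse pairs to a sparse set, as in [8, 7].

**Lemma 2.2.** *Let $0<\theta\le1/2$, let $h\ge1$ be an integer, and color the pairs of a set $V$ with $t:=\theta^h|V|\ge16$. Suppose that every $S\subseteq V$ with $|S|\ge t$ contains sets $X,Y$ of size at least $2\theta|S|$ with blue density at most $\xi=2^{-h}$ between them. Then some set of size at least $t/2$ has blue density at most $40\xi$.*

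**Proof.** We show by induction on $j\le h$ that every $S$ with $|S|\ge\theta^{-j}t$ carries a probability distribution $\pi$, with all values at most $1/t$, for which two independent samples form a blue edge with probability at most $2^{-j}+4\xi$. For $j=0$ take the uniform distribution.

For $j>0$ take $X,Y$ from the hypothesis. At least half of $X$ has at most $2\xi|Y|$ blue neighbors in $Y$. Induction gives a distribution $\pi_1$ on this half. At least half of the vertices of $Y$ have a blue neighborhood of $\pi_1$-measure at most $4\xi$, and induction gives $\pi_2$ on them. Then $\pi=(\pi_1+\pi_2)/2$ works.

Finally take $j=h$ and $S=V$, and select each $v$ independently with probability $t\pi(v)$. By Chebyshev's inequality, at least $t/2$ vertices are selected with probability at least $3/4$. By Markov's inequality, they span at most $10\xi t^2$ ordered blue pairs with probability at least $1/2$. $\Box$

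For the rest of this section fix a coloring of the pairs of $V$, and let $\mu$ be the uniform distribution on $V$. Put $R(x,y)=1$ if $xy$ is a red edge and $R(x,y)=0$ otherwise. Let $B(y)=\{z:R(y,z)=0\}$, which consists of $y$ and its blue neighbors. For a collection $W$ of vertices let $B(W)=\bigcap_{y\in W}B(y)$, with $B(\emptyset)=V$.

For distributions $\alpha,\beta$ and a function $f$ on $V$, write
$$\alpha(f)=\sum_x\alpha(x)f(x),\qquad R\alpha(z)=\sum_x\alpha(x)R(x,z),\qquad \mathrm{KL}(\alpha\|\beta)=\sum_x\alpha(x)\log\frac{\alpha(x)}{\beta(x)},$$
and set $I(\alpha)=\mathrm{KL}(\alpha\|\mu)$. Note that $\alpha(R\beta)=\beta(R\alpha)$. We use two standard inequalities, the second for any $S\subseteq V$:
$$\alpha(f)-\mathrm{KL}(\alpha\|\beta)\le\log\beta(e^f),\tag{2}$$
$$\mathrm{KL}(\alpha\|\beta)\ge\alpha(S)\log\frac1{\beta(S)}-\eta(\alpha(S)).\tag{3}$$
Here $\eta$ is the binary entropy function. It satisfies $\eta(a)=\eta(1-a)\le\log2$, and $\eta(a)\le Ka+e^{-K}$ for every $K$.

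**Definition 2.3.** The coloring is *$(m,K)$-dense* if $1-\alpha(R\beta)\ge e^{-K}$ for all distributions $\alpha,\beta$ with $I(\alpha)+I(\beta)\le m$.

**Lemma 2.4.** *If the coloring is not $(m,K)$-dense, then there are sets $X,Y$ of measure at least $e^{-2m-7}$ with blue density at most $8e^{-K}$ between them.*

**Proof.** Suppose there are no such sets. Then
$$\mathbb E_{x,y\sim\mu}\,f(x)g(y)(1-R(x,y))\ge8e^{-K}\big(\mu(f)\mu(g)-e^{-2m-7}\big)$$
for all indicator functions $f,g$. Both sides are affine in each function, so this holds for all $f,g:V\to[0,1]$.

Let $I(\alpha)+I(\beta)\le m$. The positive part of $\log(\alpha/\mu)$ has $\alpha$-mean at most $I(\alpha)+1$, so $\alpha/\mu\le e^{2I(\alpha)+2}$ with $\alpha$-probability at least $1/2$. Hence $f=\min(1,e^{-2I(\alpha)-2}\alpha/\mu)$ has $\mu(f)\ge\frac12e^{-2I(\alpha)-2}$. Defining $g$ from $\beta$ in the same way, we obtain $1-\alpha(R\beta)\ge8e^{-K}(\frac14-e^{-3})\ge e^{-K}$. Thus the coloring is $(m,K)$-dense. $\Box$

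A greedy embedding keeps, for each unembedded vertex, a set $C$ of possible images. Even if red is sparse in $V$, it can be dense between two such sets. We therefore measure $C$ by how much of it is expected to survive about $\gamma$ further neighbors, drawn from an adversarial distribution. Jaffe and Naylor [9] also keep a sparse color under control during a greedy embedding, by a different method and for bounded degree graphs with few triangles.

Fix $A\ge1$, and let $\mathcal P$ be the compact convex set of distributions $\tau$ with $I(\tau)\le A$.

**Definition 2.5.** For $\gamma>0$, a nonempty $C\subseteq V$ and $\tau\in\mathcal P$, let
$$Z(C,\tau)=\sum_{z\in C}\mu(z)e^{-\gamma R\tau(z)},\qquad \phi(C,\tau)=-\log Z(C,\tau)-I(\tau).$$
The *potential* of $C$ is $\Phi_\gamma(C)=\max_{\tau\in\mathcal P}\phi(C,\tau)$, and $\Phi_\gamma(\emptyset)=\infty$.

The function $\phi(C,\cdot)$ is concave. Taking $\tau=\mu$ shows that $\mu(C)\ge e^{-\Phi_\gamma(C)}$. Let $\nu_\tau$ be the distribution on $C$ proportional to $e^{-\gamma R\tau(z)}$. Every distribution $\nu$ on $C$ satisfies
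$$-\log Z(C,\tau)=I(\nu)+\gamma\,\nu(R\tau)-\mathrm{KL}(\nu\|\nu_\tau).\tag{4}$$
In particular, if all red degrees are at most $\epsilon|V|$, then the choice $\nu=\mu$ gives $\Phi_\gamma(V)\le\epsilon\gamma$.

For a function $f$ on $V$, put $M(f)=\max_{\tau\in\mathcal P}(\tau(f)-I(\tau))$.

**Lemma 2.6.** *(a) If $\sigma$ attains $M(f)$, then $\tau(f)-I(\tau)\le M(f)-\mathrm{KL}(\tau\|\sigma)$ for all $\tau\in\mathcal P$.*

*(b) If $\sigma$ attains $\Phi_\gamma(C)$ and $\nu=\nu_\sigma$, then $I(\nu)\le\Phi_\gamma(C)$, and every $\tau\in\mathcal P$ satisfies $\nu(R\tau)\le(\Phi_\gamma(C)+A)/\gamma$ and*
$$\phi(C,\tau)\le\Phi_\gamma(C)-\mathrm{KL}(\nu\|\nu_\tau)-\mathrm{KL}(\tau\|\sigma).$$

**Proof.** (a) The distribution $\sigma$ has full support, since otherwise the derivative of the objective towards $\mu$ would be $+\infty$. Its derivative towards $\tau$ is
$$\sum_x(\tau(x)-\sigma(x))\Big(f(x)-\log\frac{\sigma(x)}{\mu(x)}\Big)\le0,$$
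which rearranges to the claim.

(b) By (4),
$$\phi(C,\tau)=I(\nu)+\big[\tau(\gamma R\nu)-I(\tau)\big]-\mathrm{KL}(\nu\|\nu_\tau).$$
The divergence $\mathrm{KL}(\nu\|\nu_\tau)$ is a smooth nonnegative function of $\tau\in\mathbb R^V$ that vanishes at $\sigma$, so its gradient there is zero. Hence the bracket has nonpositive derivative at $\sigma$ towards every point of $\mathcal P$. Being concave, it is maximized by $\sigma$. Therefore $\Phi_\gamma(C)=I(\nu)+M(\gamma R\nu)$. Both terms are nonnegative, which gives the first two assertions. The third follows from (a). $\Box$

We now show that embedding a neighbor usually raises the potential only slightly. The last part of the proof is a form of dependent random choice. It was suggested by the way nearly monochromatic rectangles are found in the work of Lovett [12] and Rothvoss [13] on low rank matrices.

**Lemma 2.7.** *Let $K\ge1$ and $\gamma\le Ae^K$, and suppose the coloring is $(50KA,K)$-dense. If $\Phi_\gamma(C)\le A$, then all $y$ outside a set of measure at most $2e^{-A}$ satisfy*
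$$\Phi_\gamma(C\cap B(y))\le\Phi_\gamma(C)+7KA/\gamma.$$

**Proof.** Put $g=7KA/\gamma$ and take $\sigma,\nu$ as in Lemma 2.6(b). The set of $y$ with $R\nu(y)>2A/\gamma$ has measure less than $e^{-A}$, since otherwise the uniform distribution on it would lie in $\mathcal P$ and contradict that lemma. Let $F$ be the set of $y$ which have $R\nu(y)\le2A/\gamma$ but violate the conclusion. Assume for contradiction that $\mu(F)\ge e^{-A}$.

We first find, for each $y\in F$, some $\sigma_y\in\mathcal P$ with
$$\mathrm{KL}(\sigma_y\|\sigma)\le g\qquad\text{and}\qquad\nu_{\sigma_y}(B(y))\le e^{-K-1}.\tag{5}$$
Write $C'=C\cap B(y)$, $a=R\nu(y)$ and $\ell(\tau)=-\log\nu_\tau(B(y))$. If $\ell(\sigma)\ge K+1$, take $\sigma_y=\sigma$. Otherwise $C'$ is nonempty, $\ell$ is continuous, and $\phi(C',\tau)=\phi(C,\tau)+\ell(\tau)$. By (3), $\mathrm{KL}(\nu\|\nu_\tau)\ge(1-a)\ell(\tau)-\eta(a)$. So whenever $\ell(\tau)\le K+1$, Lemma 2.6(b) gives
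$$\phi(C',\tau)-\Phi_\gamma(C)+\mathrm{KL}(\tau\|\sigma)\le a\ell(\tau)+\eta(a)\le(2K+1)a+e^{-K}\le g.\tag{6}$$
Since $y\in F$, a maximizer $\sigma^*$ of $\phi(C',\cdot)$ must therefore have $\ell(\sigma^*)>K+1$. Choose $\sigma_y$ on the segment from $\sigma$ to $\sigma^*$ with $\ell(\sigma_y)=K+1$. The concave function $\phi(C',\cdot)$ is at least $\Phi_\gamma(C)$ at both ends of the segment, and hence at $\sigma_y$. Now (6) yields (5).

Put $Z_y=Z(C,\sigma_y)$. By (4) and the definition of the potential,
$$\gamma\,\nu_{\sigma_y}(R\sigma_y)\le-\log Z_y\le2A.\tag{7}$$

Let $P_y$ be the law of a random multiset in which the multiplicities of the vertices $x$ are independent Poisson variables with means $\gamma\sigma_y(x)$. Define $P$ in the same way from $\sigma$. Let $P_{y,z}$ be $P_y$ conditioned on the multiset lying in $B(z)$, an event of probability $e^{-\gamma R\sigma_y(z)}$.

Choose $y\in F$ uniformly, then $z$ according to $\nu_{\sigma_y}$, and then $W$ according to $P_{y,z}$. Given $y$, the pair $(z,W)$ has probability
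$$\mu(z)\,\mathbf 1[z\in C\cap B(W)]\,P_y(W)/Z_y.$$
Thus $y$ and $z$ are independent given $W$, and the conditional law $\beta_W$ of $z$ is uniform on $C\cap B(W)$. The same formula shows that, given $y$, the mean of $1/\mu(C\cap B(W))$ is at most $1/Z_y$. By Jensen's inequality and (7), $\mathbb E\,I(\beta_W)\le2A$.

Let $\alpha_W$ be the conditional law of $y$ given $W$. Then $\mathbb E\,I(\alpha_W)$ equals $\log(1/\mu(F))$ plus the mutual information of $y$ and $W$. The latter is at most $\mathbb E\,\mathrm{KL}(P_{y,z}\|P)$. To estimate it, set
$$\kappa(x)=\sigma_y(x)\log\frac{\sigma_y(x)}{\sigma(x)}-\sigma_y(x)+\sigma(x).$$
These numbers are nonnegative and sum to at most $g$. As $u\log u+1\ge1/2$ for $u\ge0$, we also have $\sigma(x)\le2\kappa(x)+2\sigma_y(x)$. The formula for the divergence between Poisson variables gives
$$\mathrm{KL}(P_{y,z}\|P)=\gamma\sum_{x\in B(z)}\kappa(x)+\gamma\sum_{x\notin B(z)}\sigma(x)\le2\gamma g+2\gamma R\sigma_y(z).$$
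By (7), its mean is at most $14KA+4A$.

Altogether $\mathbb E\,[I(\alpha_W)+I(\beta_W)]\le21KA$. With probability at least $1/2$ this sum is at most $50KA$, and then Definition 2.3 applies to $\alpha_W,\beta_W$. Hence $z\in B(y)$ with probability at least $e^{-K}/2$. This contradicts (5). $\Box$

## 3 Proof of the main result

Here is the plan. Lemma 2.7 lets us embed a graph greedily as long as its maximum degree is well below $e^A$, so we use it inside each group of Lemma 2.1. For edges between groups we reserve a random tuple of vertices for each group, and place all earlier groups in the common neighborhood of this tuple. Every candidate set of the group then initially contains the tuple, which a set of large potential is very unlikely to do. This use of a reserved clique comes from [4, 2]. It gives Theorem 1.2.

We then alternate between sparse pairs and sparse sets, in the spirit of the amplification in [14]. A mildly unbalanced set contains a very unbalanced pair of comparatively large size. Such pairs combine into a set where one color has density about $q^{-2}$, and in that set we can find $H$ directly.

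**Lemma 3.1.** *There is an absolute constant $c_0$ such that the following holds. Let $K\ge1$, $\epsilon\ge e^{-K}$, let $Q\ge1$ be an integer, and let*
$$A\ge c_0\Big(\epsilon K^2Qd+\frac LQ+\frac L{Kd}+\log(2d)\Big).$$
*If $|V|\ge ne^A$, all red degrees are at most $\epsilon|V|$, and the coloring is $(50KA,K)$-dense, then there is a blue copy of $H$.*

**Proof.** Put $b=\lceil84Kd\rceil$ and $\Gamma=1400KQb$. For large $c_0$ we have $A\ge400$ and $\epsilon\Gamma\le A/200$. In particular $b\le\Gamma\le Ae^K$, so Lemma 2.7 applies with both $\gamma=b$ and $\gamma=\Gamma$.

*The reserved tuples.* We choose random $b$-tuples $X_Q,X_{Q-1},\dots,X_1$, in this order and one entry at a time. At a given moment let $C$ be the intersection of the sets $B(x)$ over all entries $x$ chosen so far. Let $f=\sum R(x,\cdot)$, summed over the entries already chosen in the current tuple, and let $\sigma$ attain $M(f)$. The next entry is uniform among those $x\in C$ with
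$$\Phi_\Gamma(C\cap B(x))\le\Phi_\Gamma(C)+7KA/\Gamma\qquad\text{and}\qquad R\sigma(x)\le4A/\Gamma.\tag{8}$$
Throughout this process, $\Phi_\Gamma(C)\le\epsilon\Gamma+7KAQb/\Gamma\le A/100$.

There are many such $x$. Let $\nu$ be the distribution on $C$ from Lemma 2.6(b), so that $I(\nu)\le A/100$ and $\nu(R\sigma)\le2A/\Gamma$. The second condition in (8) fails with $\nu$-probability at most $1/2$. By Lemma 2.7 and (3), the first fails with $\nu$-probability at most $(A/100+\log2)/(A-\log2)\le1/4$. The permitted vertices thus have $\nu$-measure at least $1/4$. By (3) again, they have $\mu$-measure at least $e^{-A/20}$.

By Lemma 2.6(a), (2) and (8),
$$M(f+R(x,\cdot))\le M(f)+\log\sigma\big(e^{R(x,\cdot)}\big)\le M(f)+8A/\Gamma.$$
Since $M(0)=0$, every completed tuple satisfies
$$\sum_{x\in X_j}R\tau(x)\le I(\tau)+A/100\qquad\text{for all }\tau\in\mathcal P.\tag{9}$$

Now condition on $X_{j+1},\dots,X_Q$ and fix a set $C'$ with $\Phi_b(C')>A/4$. We claim that
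$$\mathbb P(X_j\subseteq C')\le e^{-bA/6}.\tag{10}$$
We may assume $C'\ne\emptyset$. Let $\tau$ attain $\Phi_b(C')$. By (9), the indicator of the event in (10) is at most
$$e^{b(I(\tau)+A/100)}\prod_{x\in X_j}\mathbf 1_{C'}(x)e^{-bR\tau(x)}.$$
Given the earlier entries, each factor of the product has mean at most $e^{A/20}e^{-\Phi_b(C')-I(\tau)}$. As $\frac14-\frac1{20}-\frac1{100}>\frac16$, this proves (10).

*The embedding.* Order and group the vertices of $H$ by Lemma 2.1. Let $U_j=B(X_{j+1}\cup\dots\cup X_Q)$, and note that $X_j\subseteq U_j$. For an unembedded vertex $w$ of group $j$, let $C_w=U_j\cap B(Y_w)$, where $Y_w$ consists of the images of its embedded neighbors.

On reaching group $j$, we stop if one of its vertices has $\Phi_b(C_w)>A/4$. Otherwise we embed its vertices in order. The image of $u$ is chosen uniformly among the unused $y\in C_u$ that raise $\Phi_b(C_w)$ by at most $7KA/b$ for every later neighbor $w$ of $u$ in this group. All potentials in the group then stay at most $A/4+21dKA/b\le A/2$. Thus $\mu(C_u)\ge e^{-A/2}$, while by Lemma 2.7 the excluded vertices have measure at most
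$$\big(1+6de^{L/Q}\big)e^{-A}\le\tfrac12e^{-A/2}.$$
So a choice is always available, and each particular image has conditional probability at most $e^A/|V|$.

It remains to bound the probability of stopping. Let $w$ lie in group $j$ and have $k\le3d$ neighbors in earlier groups. Given all the reserved tuples, these neighbors are mapped to a prescribed $k$-tuple $Y$ with probability at most $e^{kA}|V|^{-k}$. This probability is zero unless $X_j\subseteq U_j\cap B(Y)$, because earlier groups are embedded in $B(X_j)$. For fixed $Y$, the set $U_j\cap B(Y)$ is determined by $X_{j+1},\dots,X_Q$. Applying (10) and summing over $Y$, we find that $w$ causes a stop with probability at most
$$e^{3dA-bA/6}\le e^{-11KdA}<1/n.$$
So with positive probability the process never stops, and it produces a blue copy of $H$. $\Box$

**Proof of Theorem 1.2.** Let $V$ be the set of vertices of red degree at most $2\epsilon N$. Then $|V|\ge N/2$, and red degrees within $V$ are at most $4\epsilon|V|$. Take $Q=\lceil\sqrt{L/(\epsilon K^2d)}\,\rceil$, and let $A$ be the least value allowed by Lemma 3.1 with $4\epsilon$ in place of $\epsilon$. Both $\epsilon K^3Qd$ and $KL/Q$ are at most $\epsilon K^3d+K^2\sqrt{\epsilon dL}$. Hence $100KA+8\le\Lambda$ if $c$ is large. Since there is no blue $H$, the coloring of $V$ is not $(50KA,K)$-dense, and Lemma 2.4 supplies $X$ and $Y$. $\Box$

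For the last step we use the Erdős–Szemerédi theorem in the form given by [14, Lemma 2.3]. If $\epsilon\le1/7$, $t\ge1/\epsilon$ and $s\ge t\epsilon^{-14\epsilon t}$, then every coloring of $K_s$ in which one color has at most $\epsilon\binom s2$ edges contains a monochromatic $K_t$. We combine this with the idea of Chen and Lin [2] of reserving one block of a clique for each color class of $H$.

**Lemma 3.2.** *There is an absolute constant $c_1$ such that the following holds. Let $H$ be $q$-colorable, where $16\le q\le3d$. If $|V|\ge n\exp(c_1(d\log q+L/d))$ and one color has density at most $q^{-2}/4$ in $V$, then there is a monochromatic copy of $H$.*

**Proof.** Put $b=3d$, $t=qb$, $\epsilon=q^{-2}$ and $s=\lceil t\epsilon^{-14\epsilon t}\rceil$. For large $c_1$ we have $|V|\ge\max(s,t^2)$. By Markov's inequality, at least half of the $s$-subsets of $V$ have at most $\epsilon\binom s2$ edges of the sparse color, and so contain a monochromatic $K_t$. Therefore, for one color, which we now call blue, $t$ independent uniform vertices form a blue clique with probability
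$$p\ge\frac18\binom st^{-1}\ge\frac18\Big(\frac{es}t\Big)^{-t}\ge e^{-30b^2\log q}.$$

Choose an ordered blue $t$-clique uniformly at random and cut it into blocks $X_1,\dots,X_q$ of size $b$. Let $U_i=B(\bigcup_{j\ne i}X_j)$ and $a=140d\log q+L/d$. Fix a proper $q$-coloring of $H$, and embed its vertices in an order in which each has at most $d$ earlier neighbors.

Suppose $w$ has color $i$ and its earlier neighbors have images $Y$. We stop if $U_i\cap B(Y)$ has measure less than $e^{-a}$. Otherwise we map $w$ to a uniformly chosen unused vertex of this set. As $|V|\ge2ne^a$, each image has conditional probability at most $2e^a/|V|$.

The set $U_i\cap B(Y)$ always contains $X_i$, and for fixed $Y$ it is determined by the other blocks. So for fixed $Y$, the probability that it contains $X_i$ and has measure less than $e^{-a}$ is at most $e^{-ab}/p$. Summing over $Y$ as before, $w$ causes a stop with probability at most
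$$(2e^a)^de^{-ab}/p\le\exp\big(d-2ad+270d^2\log q\big)\le e^{-2L}<1/n.$$
Thus the embedding succeeds with positive probability. $\Box$

**Proof of Theorem 1.1.** Let $D=d+\sqrt{dL}$. If $d$ is bounded or $L>d^3$, the theorem follows from (1). So assume that $d$ is large and $L\le d^3$, which gives $L/d\le D$. We may also assume $q\le d+1$.

Fix a coloring with no monochromatic $H$. Call $x$ *admissible for $h$* if, for each of the two colors, every set $S$ with $|S|\ge ne^{xD}$ has a subset of size at least $e^{-xD}|S|$ in which that color has density at most $2^{-h}$. Trivially $0$ is admissible for $0$.

**Claim.** *Let $h\ge1$ and $0\le h'\le h\le3\log_2d$ be integers. If $x$ is admissible for $h'$, then $c_2h(x+1+2^{-h'}h^4)$ is admissible for $h$, where $c_2$ is an absolute constant.*

By symmetry it suffices to find sets that are sparse in blue. Put $K=h+9$ and $\epsilon=2^{-h'}$. Since $K\log(2d)\le D$, the quantity $\Lambda$ in Theorem 1.2 is $O((1+\epsilon K^4)D)$. Let $y=x+\Lambda/D$.

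Given $S$ with $|S|\ge ne^{yD}$, use admissibility to pass to a subset of red density at most $\epsilon$, and apply Theorem 1.2 there. This gives two sets of size at least $e^{-yD}|S|$ with blue density at most $8e^{-K}\le2^{-h-6}$ between them. Now apply Lemma 2.2 with $\theta=e^{-yD}/2$ and with $h+6$ in place of $h$. It shows that $(h+7)(y+1)$ is admissible for $h$, which proves the claim.

Taking $h'=0$ shows that $O(h^5)$ is admissible for $h$. For large $h$, taking $h'=\lceil4\log_2h\rceil$ improves this to $O(h\log^5h)$. Taking the same $h'$ once more, now with the improved bound, gives
$$O\big(h\log h\,(\log\log h)^5\big)=O(h\log^2h).$$

Finally let $h=\lceil2\log_2q\rceil+2$. Suppose the coloring has at least $n\exp(cD\log q(\log\log q)^2)$ vertices, with $c$ large. Then it has a subset of size at least $n\exp(c_1(d\log q+L/d))$ in which one color has density at most $q^{-2}/4$. Lemma 3.2 gives a monochromatic $H$, a contradiction. Since $D\le2(d+\sqrt{d\log n})$, the theorem follows. $\Box$

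## 4 Concluding remarks

The factor $\log q$ in Theorem 1.1 comes from the depth of the recursion in Lemma 2.2. Theorem 1.2 finds a nearly monochromatic pair very cheaply, but says nothing about the colors inside its two sets. We must therefore search for a new unbalanced set at every level. Avoiding this repetition appears to be the main obstacle to proving $\log r(H)=\Theta(d+\log n)$ by this approach.

It would also be interesting to remove the term $\sqrt{d\log n}$, which arises from balancing the number of groups against the degrees inside them. A natural next step towards Sudakov's conjecture would be the bound $r(H)\le q^{O(d)}n$.

Our amplification uses the fact that a set which is sparse in one color is dense in the other. We do not know whether Theorem 1.1 holds for three or more colors.
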